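\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\qb}{\mathsf{b}}
\newcommand{\qt}{\mathsf{t}}
\newcommand{\ql}{\mathsf{l}}
\newcommand{\qr}{\mathsf{r}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\wt}{wt}
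\DeclareMathOperator{\Supp}{Supp}

\allowdisplaybreaks

\title[Discs, annuli and product cobordisms]{Discs, annuli and product cobordisms from skein TQFTs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact oriented $3$-manifold whose $\mathrm{SO}(3)$ Witten--Reshetikhin--Turaev vector is non-zero at infinitely many prime levels. We show that these vectors determine which curves of $\partial M$ bound discs in $M$, and which pairs of disjoint curves cobound annuli. As a consequence, asymptotic faithfulness extends from mapping classes to cobordisms: a cobordism which acts like a mapping class at infinitely many prime levels is a mapping cylinder, up to connected sum with a closed manifold. Handlebodies are detected in the same sense. The proofs rest on a recurrence for the colored Jones polynomial of a framed link, whose leading term is a product of binomials attached to embedded surfaces.
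\end{abstract}

\maketitle

{\small \noindent {\em Keywords:} TQFT, Dehn's lemma, asymptotic faithfulness, normal surfaces.

\smallskip

\noindent {\em 2020 Mathematics Subject Classification.} Primary: 57K16, 57K31. Secondary: 57K30, 39A13.}

\tableofcontents

\section{Introduction}
A topological quantum field theory turns a $3$-manifold with boundary into a vector and a cobordism into a linear map. It is usually easy to see how a topological feature constrains the vector: for instance a curve bounding a disc acts on it by a scalar. The converse problem, to recover topology from the vector, is much less understood.

This problem is visible in the work of Costantino and Faitg \cite{CF}. They build from stated skein modules a functor on the category $\mathrm{Cob}$ of connected surfaces with one boundary component. For a finite-dimensional factorizable Hopf algebra they identify it with the endomorphisms of the Kerler--Lyubashenko TQFT \cite{KL}, an operation which gives the same bimodule to all cobordisms between two given surfaces. For these algebras the topological information thus lies in the vectors themselves, and they ask whether such vectors exist for infinite-dimensional algebras, like $\mathcal{O}_q(\mathrm{SL}_2)$. The closest substitute we have is the sequence of Witten--Reshetikhin--Turaev TQFTs at all levels, and the question addressed here is what this sequence remembers of a cobordism. For mapping cylinders the answer is known:

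\begin{theorem}[\cite{An,FWW}]\label{thmAFintro}
A mapping class of a closed oriented surface which acts by a scalar in the quantum $\mathrm{SU}(2)$ representations of all levels is central.
\end{theorem}
\noindent The known proofs use the action of a mapping class on curves or on the moduli space of flat connections. They do not apply to a cobordism which is not known in advance to be a cylinder.

\smallskip

We fix the setting before stating our results. We use the $\mathrm{SO}(3)$ theories $(V_p,Z_p)$ of \cite{BHMV}, for odd primes $p$. Throughout, $M$ is a compact, connected, oriented $3$-manifold with non-empty boundary, and $Z_p(M)\in V_p(\partial M)$ is its vector. A simple closed curve $\gamma\subset\partial M$ acts on $V_p(\partial M)$ by a curve operator $C_\gamma$, which has at most $(p-1)/2$ eigenvalues. We say that $M$ is {\em visible} if $Z_p(M)\neq0$ for infinitely many $p$. This holds for example if $M$ embeds in a rational homology sphere, by \cite{Mu}.

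\smallskip

The paper has three aims:
\begin{enumerate}
\item to recover the discs and annuli of a visible manifold from its vectors (Thm.\,\ref{thmDiscIntro} and \ref{thmAnnIntro}),
\item to extend Theorem \ref{thmAFintro} to cobordisms (Thm.\,\ref{thmCobIntro}),
\item and to prove the link between colored Jones polynomials and embedded surfaces on which both rest (Thm.\,\ref{thmRecIntro}).
\end{enumerate}

The first result is a quantum version of Dehn's lemma, in the form of a dichotomy.

\begin{theorem}[see \S\ref{subDiscs}]\label{thmDiscIntro}
Let $\gamma\subset\partial M$ be a simple closed curve.
\\1. If $\gamma$ bounds a disc in $M$, then $Z_p(M)$ lies in a single eigenspace of $C_\gamma$.
\\2. Otherwise there is $c>0$ such that, for every large prime $p$ with $Z_p(M)\ne0$, the vector $Z_p(M)$ has a non-zero component in at least $cp$ eigenspaces of $C_\gamma$.
\end{theorem}
\noindent The Dehn twist along $\gamma$ has the same eigenspaces as $C_\gamma$. So if it fixes the line spanned by $Z_p(M)\neq0$ for infinitely many $p$, then $\gamma$ bounds a disc.

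\begin{theorem}[see \S\ref{subDiscs}]\label{thmAnnIntro}
Let $\gamma_0,\gamma_1\subset\partial M$ be disjoint simple closed curves. If $C_{\gamma_0}Z_p(M)=C_{\gamma_1}Z_p(M)$ and $Z_p(M)\neq0$ for infinitely many $p$, then the two curves cobound an embedded annulus in $M$, or both bound discs. Conversely, in these two cases the equality holds for all $p$.
\end{theorem}

No irreducibility, hyperbolicity or homological hypothesis is made on $M$. This is what allows us to recognize a cylinder among all cobordisms.

\begin{theorem}[see \S\ref{subCob}]\label{thmCobIntro}
1. Let $H$ be a handlebody and let $\partial M$ be identified with $\partial H$. If $Z_p(M)$ is a non-zero multiple of $Z_p(H)$ for infinitely many $p$, then $M\cong H\# M_0$ relative to the boundary, for some closed manifold $M_0$.
\\2. Let $M$ be a cobordism from a closed connected surface $\Sigma$ of genus $g\geq1$ to itself, and let $f$ be a mapping class of $\Sigma$. If $Z_p(M)$ is a non-zero multiple of the action of $f$ on $V_p(\Sigma)$ for infinitely many $p$, then $M$ is the connected sum of a closed manifold and of the mapping cylinder of $fz$, with $z$ central. In particular $z=1$ if $g\ge3$.
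\end{theorem}
\noindent In $\mathrm{Cob}$ the mapping cylinders are handlebodies, so item 1 applies to them, with no central ambiguity. The theorems also have a consequence for skein modules at generic $q$ (Cor.\,\ref{corSkein}).

\smallskip

We now describe the main tool. Let $J_L(n_0,\dots,n_d)\in\ZZ[v^{\pm1/2}]$ be the colored Jones polynomial of a framed link $L=L_0\cup\dots\cup L_d\subset S^3$, extended by $0$ when some $n_j\le0$. Let $\tau_j$ be the shift $n_j\mapsto n_j+1$ and $\tau^{\ba}=\prod_j\tau_j^{a_j}$. Longitudes are those given by the framing.

\begin{theorem}[see \S\ref{subRec}]\label{thmRecIntro}
There is a recurrence
\begin{equation}\label{eqRec}
\prod_i\bigl(\tau^{\ba_i}-v^{b_i}\bigr)\,J_L+\sum_{j=1}^{s}v^{-jn_0}P_j(\tau)\,J_L=0,
\end{equation}
where $s\ge1$, the $P_j$ are Laurent polynomials over $\ZZ[v^{\pm1/2}]$, and the product is finite, possibly empty, with $\ba_i\in\ZZ^{d+1}$, $b_i\in\ZZ$ and $a_{i0}>0$. For each $i$ there are a number $\lambda_i>0$ and a connected surface $F_i$, properly embedded in the exterior of $L$, such that $\partial F_i$ consists of $|a_{ij}|/\lambda_i$ longitudes of each $L_j$ and
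\[ b_i\le\lambda_i\,\chi(F_i). \]
\end{theorem}
\noindent The surfaces need not be orientable or essential. The direction of the inequality is the important point: cancellations in the state sum can only lower an exponent, so a large exponent forces a surface with large Euler characteristic. We apply \eqref{eqRec} to a surgery presentation of the double of $M$.

\begin{remark}
That $J_L$ satisfies recurrences is due to Garoufalidis and L\^e \cite{GL}, by the method of Wilf and Zeilberger \cite{WZ}. Euler characteristics of surfaces appear as exponents in \cite{FK,GHRS} and in the refinement by Kalfagianni and Tran \cite{KT} of Garoufalidis's slope conjecture \cite{Ga}. The four-term form of the $R$-matrix goes back to Faddeev \cite{Fa}. Its relation with the decomposition of a crossing into tetrahedra \cite{We} is well known, see \cite{HI,DG}; we need a piecewise linear version of it which includes the linear terms. The argument of \S\ref{secAlg} is modelled on Kashiwara's proof of the rationality of the roots of $b$-functions \cite{Ka}.

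The simplest instance of Theorem \ref{thmDiscIntro}, the longitude of a knot in $S^3$, says that a non-trivial knot has a non-trivial colored Jones polynomial. The same property is claimed for the Jones polynomial itself in \cite{CC}; we have not checked that argument and do not use it.
\end{remark}

Two things are not done here. We say nothing about closed manifolds: removing $M_0$ from Theorem \ref{thmCobIntro}, when the multiples are equal to $1$, amounts to showing that the invariants $Z_p$ detect $S^3$. And we do not construct the functors asked for in \cite{CF}.

\section{Preliminaries}
In all the paper $\Bbbk=\ZZ[v^{\pm1/2}]$, and
\[ \{z\}=v^z-v^{-z},\qquad [z]=\{z\}/\{1\},\qquad \{k\}!=\{1\}\{2\}\cdots\{k\}. \]
We put $1/\{k\}!=0$ for $k<0$.

\subsection{The colored Jones polynomial}\label{subJones}
The $n$-dimensional module of quantum $\mathfrak{sl}_2$ has a basis $u_h$, indexed by the weights $h=n-1,n-3,\dots,1-n$, with
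\[ Hu_h=hu_h,\qquad Eu_h=\bigl[\tfrac{n-1-h}2\bigr]u_{h+2},\qquad Fu_h=\bigl[\tfrac{n-1+h}2\bigr]u_{h-2}. \]
The $R$-matrix and its inverse are (see e.g. \cite[Ch.\,4]{Oh})
\begin{align*}
R&=v^{H\otimes H/2}\sum_{k\ge0}v^{k(k-1)/2}\frac{\{1\}^{2k}}{\{k\}!}E^k\otimes F^k,\\
R^{-1}&=\sum_{k\ge0}(-1)^kv^{-k(k-1)/2}\frac{\{1\}^{2k}}{\{k\}!}\,(E^k\otimes F^k)\,v^{-H\otimes H/2}.
\end{align*}
Braids are read upwards. At a crossing of sign $\epsilon$ we apply $R^\epsilon$, with the first factor on the over strand. If $L$ is the closure of a braid with the blackboard framing, then $J_L$ is the trace of the braid operator composed with $v^H\otimes\dots\otimes v^H$.

The $k$-th term raises the weight of the over strand by $2k$ and lowers that of the under strand by $2k$. Let $n_o,n_u$ be the colors of these strands, and $\bar h_o,\bar h_u$ the means of their incoming and outgoing weights. With $\langle z\rangle_k=\prod_{l=0}^{k-1}\{z+\frac{k-1}2-l\}$, the matrix entry is
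\begin{equation}\label{eqEntry}
\epsilon^k\,v^{\frac\epsilon2(\bar h_o\bar h_u-k)}\,v^{\frac k2(\bar h_u-\bar h_o)}\;\frac{\bigl\langle\frac{n_o-\bar h_o}2\bigr\rangle_k\bigl\langle\frac{n_u+\bar h_u}2\bigr\rangle_k}{\{k\}!}.
\end{equation}
The exponent $\frac k2(\bar h_u-\bar h_o)$ equals $\frac18(\sum h_{\mathrm{in}}^2-\sum h_{\mathrm{out}}^2)$. These exponents add up to $0$ over a closed diagram, so we omit them from now on.

\subsection{The \texorpdfstring{$\mathrm{SO}(3)$}{SO(3)} TQFT}\label{subTQFT}
For an odd prime $p$, specialize $v=-e^{i\pi/p}$ and $v^{1/2}=v^{(p+1)/2}$. Both have order $p$. We take the theory of \cite{BHMV} at $A=-v^{1/2}$, with complex coefficients. The framing anomaly only contributes non-zero scalars, and we ignore it. We use the following standard facts \cite{BHMV,KM}.
\begin{enumerate}
\item At this root of unity, the restriction of $J_L$ to positive colors extends to a function on $(\ZZ/p)^{d+1}$ which is odd in each variable.
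\item If a closed manifold is obtained by surgery on $L'$ and contains a framed link $L$ colored by $\bn$, then the invariant of the pair is
\[ \mathrm{const}\cdot\sum_{\bn'}\Bigl(\prod_j\{n'_j\}\Bigr)J_{L\cup L'}(\bn,\bn'). \]
Each $n'_j$ runs over $\ZZ/p$, and the constant is non-zero and independent of $\bn$.
\item The space $V_p(\Sigma)$ has a positive definite Hermitian form, which computes the invariants of manifolds glued along $\Sigma$.
\item Let $\gamma_0,\dots,\gamma_d\subset\Sigma$ be disjoint simple closed curves, framed by $\Sigma$. Then $V_p(\Sigma)$ is an orthogonal sum of subspaces indexed by $\bfm\in(\ZZ/p\setminus0)^{d+1}$, taken up to the sign of each $m_j$. On such a subspace, inserting $\gamma_j$ with color $n$ acts by $\{nm_j\}/\{m_j\}$, and the Dehn twist along $\gamma_j$ acts by $v^{(m_j^2-1)/2}$.
\end{enumerate}
We let $C_\gamma$ be the insertion with color $2$. Its eigenvalues are among the $v^m+v^{-m}$, and $-C_\gamma$ is the action of $\gamma$ as a Kauffman bracket skein.

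\subsection{Normal discs as movies}\label{subNormal}
Give real weights to the six edges of a tetrahedron, and form the three sums of the weights of opposite edges. Suppose that the largest sum is attained at least twice. Then the weights are those of a unique real combination of the four normal triangles and of $x\geq0$ normal quadrilaterals of one type. These quadrilaterals miss the pair of edges with the smallest sum, and $2x$ is the difference between the largest and the smallest sum. When the five coefficients are non-negative integers, we get a family of disjoint discs.

A flip of the diagonal of a square corresponds to a tetrahedron, with two bottom and two top faces. We regard the family of discs as a movie from the arcs in the bottom faces to the arcs in the top faces, constant on the sides of the square. A quadrilateral which misses both diagonals is then a saddle. Every other disc is the product of an arc and an interval.

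\section{Recurrences attached to a Lagrangian subspace}\label{secAlg}
This section is purely algebraic. Its goal is to find an operator which annihilates a product of quantum factorials, uses only a prescribed set of monomials, and has an explicit leading term.

\subsection{The statement}
Fix $N\ge1$, and declare each index $a\in\{1,\dots,N\}$ to be either {\em factorial} or {\em cutoff}. Write elements of $\RR^{2N}$ as $w=(\kappa,y)$, put $w_a=(\kappa_a,y_a)$, and let
\[ \omega(w,w')=\kappa\cdot y'-y\cdot\kappa'. \]
The quantum torus $\TT$ is the $\Bbbk$-algebra with basis $X^w$, $w\in\ZZ^{2N}$, and product $X^wX^{w'}=v^{\omega(w,w')/2}X^{w+w'}$. Let $\mathcal{Z}\subset\RR^N$ be the set of points with factorial coordinates in $\ZZ$ and cutoff coordinates in $\frac12+\ZZ$. Then $\TT$ acts on functions $g:\mathcal{Z}\to\QQ(v^{1/2})$ by
\[ (X^wg)(k)=v^{y\cdot k+y\cdot\kappa/2}\,g(k+\kappa). \]
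The function
\[ W(k)=\prod_{a\text{ factorial}}\frac1{\{k_a\}!}\ \prod_{a\text{ cutoff}}\mathbf{1}_{k_a>0} \]
is annihilated by the following commuting elements, in which $X_a^{(i,j)}$ is the monomial with exponent $(i,j)$ in the $a$-th plane:
\[ R_a=\begin{cases}X_a^{(0,1)}-X_a^{(0,-1)}-X_a^{(-1,0)}&(a\text{ factorial}),\\[.3em]
v^{-1/2}X_a^{(0,1)}-v^{1/2}X_a^{(0,-1)}-X_a^{(-1,1)}+X_a^{(-1,-1)}&(a\text{ cutoff}).\end{cases} \]
The second formula expresses that $\{k-\frac12\}(\mathbf{1}_{k>0}-\mathbf{1}_{k>1})=0$.

The {\em weight} of $X^m$ at $w\in\RR^{2N}$ is $\omega(w,m)$. Let $\deg_wR_a$ be the largest weight of a term of $R_a$, and $\mathrm{in}_wR_a$ the sum of the terms of that weight.

\begin{definition}\label{defTrop}
1. A vector $w$ is tropical if each $\mathrm{in}_wR_a$ has at least two terms. Explicitly, $\max(\kappa_a,-\kappa_a,y_a)$ is attained at least twice for $a$ factorial, and $\kappa_ay_a=0$ for $a$ cutoff. We put
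\[ \|w\|=\frac12\sum_{a\text{ factorial}}|\kappa_a|+\frac12\sum_{a\text{ cutoff}}|y_a|. \]
2. A non-zero tropical vector $w$ of a subspace $\LL$ is extremal if every $w'\in\LL$ with $w'_a\in\RR w_a$ for all $a$ is a multiple of $w$.
\end{definition}

Let $\LL\subset\RR^{2N}$ be a rational Lagrangian subspace and $\xi\in\ZZ^{2N}\setminus\LL$. Put $\LL_\ZZ=\LL\cap2\ZZ^{2N}$. The monomials with exponent in $\LL_\ZZ$ span a commutative algebra $\Bbbk[\LL_\ZZ]$.

\begin{theorem}\label{thmAlg}
The left ideal $\sum_a\TT R_a$ contains an element
\[ \prod_i\bigl(X^{w_i}-v^{e_i}\bigr)+\sum_{j=1}^{s}X^{-j\xi}Q_j,\qquad Q_j\in\Bbbk[\LL_\ZZ], \]
where each $w_i\in\LL_\ZZ$ is tropical and extremal, $\omega(w_i,\xi)>0$, and $e_i$ is an integer with $e_i\le-\|w_i\|$.
\end{theorem}

The proof occupies the rest of the section. The quantity $\|w\|$ comes from the following computation.

\begin{lemma}\label{lemBinom}
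Let $w\in2\ZZ^{2N}$ be tropical. For each $a$ with $w_a\neq0$, choose one of the two terms $T_a$ of $\mathrm{in}_wR_a$ and write $T_a^{-1}\,\mathrm{in}_wR_a=1-U_a$. Then $v^{\|w\|}X^w$ is a product of integer powers of the $U_a$.
\end{lemma}
\begin{proof}
The other choice of $T_a$ inverts $U_a$. Up to inversion, $U_a$ is as follows:
\[ \begin{array}{ll|ll}
\multicolumn{2}{c|}{a\text{ factorial}}&\multicolumn{2}{c}{a\text{ cutoff}}\\ \hline
y_a=\kappa_a>0:&v^{1/2}X_a^{(1,1)}&y_a=0:&X_a^{(1,0)}\\
y_a=-\kappa_a>0:&-v^{1/2}X_a^{(-1,1)}&y_a>0:&vX_a^{(0,2)}\\
y_a<\kappa_a=0:&X_a^{(0,-2)}&y_a<0:&vX_a^{(0,-2)}
\end{array} \]
The sign disappears because $w$ is even.
\end{proof}

\subsection{A filtered complex}
Let $\mathcal{R}$ be the algebra generated by $\Bbbk[\LL_\ZZ]$ and $X^{-\xi}$. It is a skew polynomial ring over a Noetherian ring, twisted by an automorphism, and hence is left Noetherian. Let
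\[ \mathcal{A}=\{w\in\LL\mid\omega(w,\xi)=1\}. \]
On this affine space the monomials of $\Bbbk[\LL_\ZZ]$ have weight $0$ and $X^\xi$ has weight $1$.

Choose a term $T_a$ of $R_a$ for each $a$. The set of $w\in\mathcal{A}$ where each $T_a$ has weight $\deg_wR_a$ is a rational polyhedron, which we call a {\em cell} if it is non-empty. The cells are the traces on $\mathcal{A}$ of the maximal cones of a complete fan, namely the product of the normal fans of the Newton polygons of the $R_a$. So they cover $\mathcal{A}$, contain no line, and meet along common faces. Let $\mathcal{V}$ be the finite set of their vertices. A tropical vertex $w$ is extremal: the smallest cone of the fan containing it is $\prod_a\RR_{\ge0}w_a$, and the span of this cone meets $\mathcal{A}$ only at $w$.

Let $\mathcal{K}=\bigoplus_{A\subset\{1,\dots,N\}}\TT e_A$ be the Koszul complex of the right multiplications by the $R_a$:
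\[ \partial(ue_A)=\sum_{a\in A}\pm uR_a\,e_{A\setminus a}. \]
It is a complex of left $\TT$-modules, and $H_0(\mathcal{K})$ is $\mathcal{P}=\TT/\sum_a\TT R_a$. The weight of a basis element is the function
\[ \wt_w(X^me_A)=\omega(w,m)+\sum_{a\in A}\deg_wR_a,\qquad w\in\mathcal{A}. \]
It is affine on each cell, and $\partial$ does not increase it.

For a non-empty set $S$ of cells, let $\Omega_S$ be their intersection. We only consider those $S$ with $\Omega_S\ne\varnothing$. Given real numbers $\bc=(c_w)_{w\in\mathcal{V}}$, let $\mathcal{K}_\bc(S)\subset\mathcal{K}$ be the span of the basis elements whose weight is bounded above on $\Omega_S$ and is at most $c_w$ at each $w\in\mathcal{V}\cap\Omega_S$. This is a subcomplex of $\mathcal{R}$-modules, and it grows with $S$. We can thus form the \v{C}ech double complex
\[ \mathcal{C}_\bc=\bigoplus_S\mathcal{K}_\bc(S), \]
in which $ue_A\in\mathcal{K}_\bc(S)$ has total degree $|A|-|S|+1$. When all the $c_w$ are equal to $c$ we write $\mathcal{C}_c$. The condition then says that the weight is at most $c$ on all of $\Omega_S$.

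\begin{lemma}\label{lemFinite}
The homology of $\mathcal{C}_0$ is a finitely generated $\mathcal{R}$-module.
\end{lemma}
\begin{proof}
Filter $\mathcal{C}_0$ by $|A|$. Since $\mathcal{R}$ is Noetherian it suffices to treat the associated graded complex, which has only the \v{C}ech differential. It is the direct sum, over the basis elements $z=X^me_A$, of the complexes $\mathcal{C}^z$ spanned by the $S$ such that $\wt(z)\le0$ on $\Omega_S$.

Let $O_z\subset\mathcal{A}$ be the open set where $\wt(z)>0$. The cells cover $\mathcal{A}$, and their traces cover $O_z$, by finitely many relatively closed convex sets. The complex $\mathcal{C}^z$ is the relative cochain complex of the nerves of these two covers. By the nerve theorem it is acyclic whenever $O_z$ is contractible.

Let $\bar m$ be the linear part of the affine function $\omega(\cdot,m)$ on $\mathcal{A}$. Suppose that its norm exceeds the sum of the Lipschitz constants of the functions $\deg_wR_a$. Then in the direction of $\bar m$ the function $\wt(z)$ increases strictly from $-\infty$ to $+\infty$. So $O_z$ is the region above the graph of a continuous function, and it is contractible.

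The kernel of $m\mapsto\bar m$ is $\LL+\RR\xi$. Hence the remaining $m$ lie in finitely many cosets of $\LL_\ZZ\oplus\ZZ\xi$. For a given coset and given $A$ and $S$, the basis elements of $\mathcal{K}_0(S)$ span either $0$ or a free $\mathcal{R}$-module of rank one. So the remaining summands form a finitely generated $\mathcal{R}$-module.
\end{proof}

For $w\in\mathcal{V}$ fix an integer $\mu_w>0$ such that $\hat w=\mu_ww$ is in $\LL_\ZZ$. All weights at $w$ lie in $\frac1{\mu_w}\ZZ$.

\begin{lemma}\label{lemGraded}
Let $w\in\mathcal{V}$, assume $c_w\in\frac1{\mu_w}\ZZ$, and let $\bc'$ be obtained from $\bc$ by subtracting $1/\mu_w$ from $c_w$.
\\1. If $w$ is not tropical, then $\mathcal{C}_\bc/\mathcal{C}_{\bc'}$ is acyclic.
\\2. If $w$ is tropical, then a power of $X^{\hat w}-v^{\mu_wc_w-\|\hat w\|}$ annihilates the homology of $\mathcal{C}_\bc/\mathcal{C}_{\bc'}$.
\end{lemma}
\begin{proof}
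By the finite filtration by $|S|$, it is enough to prove these statements for each complex $\mathcal{G}=\mathcal{K}_\bc(S)/\mathcal{K}_{\bc'}(S)$. This complex is zero unless $w\in\Omega_S$. In that case it is spanned by the basis elements of $\mathcal{K}_\bc(S)$ whose weight at $w$ is exactly $c_w$.

Let $(T_a)$ be the terms defining one of the cells of $S$. The map $ue_A\mapsto u\prod_{a\in A}T_a$ preserves weights on $\Omega_S$. It identifies $\mathcal{G}$ with the Koszul complex of the right multiplications by the $T_a^{-1}R_a$ on the module $\mathcal{G}_0$ of degree $0$. Each term of $T_a^{-1}R_a$ has weight at most $0$ on $\Omega_S$. So it acts on $\mathcal{G}_0$, and it acts by zero if its weight at $w$ is negative. We may therefore replace $R_a$ by $\mathrm{in}_wR_a$.

1.\ For some $a$ we have $T_a^{-1}\mathrm{in}_wR_a=1$, so the Koszul complex is acyclic.

2.\ In the notation of Lemma \ref{lemBinom}, right multiplication by $U_a$ is a chain map. It induces the identity on homology, because $1-U_a$ is one of the Koszul operators. By that lemma, $v^{\|\hat w\|}X^{\hat w}U^-=U^+$, where $U^+$ and $U^-$ are products of non-negative powers of the $U_a$. A monomial $u$ of weight $c_w$ at $w$ satisfies $X^{\hat w}u=v^{\mu_wc_w}uX^{\hat w}$. Therefore
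\[ X^{\hat w}\,u\,U^-=v^{\mu_wc_w-\|\hat w\|}\,u\,U^+\qquad(u\in\mathcal{G}_0), \]
and $X^{\hat w}$ acts on the homology by the scalar $v^{\mu_wc_w-\|\hat w\|}$.
\end{proof}

\subsection{Proof of Theorem \ref{thmAlg}}
Fix a cell $\Omega$. The projection to the summand $S=\{\Omega\}$ is a chain map $\mathcal{C}_\bc\to\mathcal{K}$. Let $\mathcal{N}_\bc\subset\mathcal{P}$ be the image of $H_0(\mathcal{C}_\bc)$. The element $1$, placed on every cell, is a cycle of $\mathcal{C}_0$. So the class $\bar1\in\mathcal{P}$ of $1$ lies in $\mathcal{N}_0$. Left multiplication by $X^{-\xi}$ lowers all weights by $1$, so $\mathcal{N}_{-j}=X^{-j\xi}\mathcal{N}_0$ for every integer $j$.

Let $\mathcal{P}'=\bigcup_jX^{j\xi}\mathcal{R}\bar1$. By Lemma \ref{lemFinite} the $\mathcal{R}$-module $\mathcal{N}_0\cap\mathcal{P}'$ is finitely generated. Hence there is $j\geq1$ with
\[ \mathcal{N}_0\cap\mathcal{P}'\subset X^{(j-1)\xi}\mathcal{R}\bar1. \]
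Now pass from $\bc=0$ to $\bc=-j$ in finitely many steps of the kind considered in Lemma \ref{lemGraded}. At each step, the long exact sequence shows that a power of the corresponding binomial maps $\mathcal{N}_\bc$ into $\mathcal{N}_{\bc'}$. No factor is needed if the vertex is not tropical. Let $B$ be the product of all these powers. Since $c_w\le0$ at each step, its factors have the required form. We obtain
\[ B\bar1\in\mathcal{N}_{-j}\cap\mathcal{P}'=X^{-j\xi}(\mathcal{N}_0\cap\mathcal{P}')\subset X^{-\xi}\mathcal{R}\bar1, \]
which is the assertion. \qed

\section{The case of the colored Jones polynomial}\label{secJones}
The goal of this section is Theorem \ref{thmRecIntro}. We write $J_L$ as a sum to which Theorem \ref{thmAlg} applies, and then turn its tropical vectors into surfaces.

\subsection{The state sum}\label{subState}
Present $L$ as the closure of a braid on $\nu$ strands, with the blackboard framing. This is possible because a stabilization changes the framing by $\pm1$. After inserting cancelling pairs of crossings, we can assume that the diagram is connected and has $c\geq1$ crossings. It then has $c+2$ regions.

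A crossing $x$ has a sign $\epsilon$, an over-pass $o$, an under-pass $u$, and four quadrants $\qb,\qt,\ql,\qr$ (bottom, top, left, right). At a positive crossing the over strand goes from bottom left to top right. A {\em segment} is a piece of the diagram between two consecutive passes. On each component $L_j$ we choose a segment, and we put on it an {\em over-mark} and an {\em under-mark}.

Let $\Lambda$ be the real vector space of the following data: a color $n_j$ for each component, a number $k_a$ for each quadrant, and a number $h$ for each segment. We require that $h$ increases by $2k_x$ at the over-pass of $x$ and decreases by $2k_x$ at its under-pass, where $k_x=k_\qb+k_\qt+k_\ql+k_\qr$. If $h_j$ is the value of $h$ on the marked segment of $L_j$, put
\[ k_j^-=\tfrac12(n_j-h_j),\qquad k_j^+=\tfrac12(n_j+h_j). \]
The $k_a$ and the $k_j^\pm$ embed $\Lambda$ in $\RR^N$, with $N=4c+2d+2$. We declare the $k_a$ factorial and the $k_j^\pm$ cutoff. A {\em state} is a point of $\Lambda\cap\mathcal{Z}$.

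For each crossing define
\begin{gather*}
A_x=\epsilon(k_\qb-k_\qt)+(k_\qr-k_\ql),\qquad B_x=\epsilon(k_\qb-k_\qt)-(k_\qr-k_\ql),\\
\Psi_x=\frac\epsilon2\bar h_o\bar h_u+\frac{n_o-\bar h_o}2A_x+\frac{n_u+\bar h_u}2B_x+\epsilon(k_\qb k_\qt-k_\ql k_\qr).
\end{gather*}
Consider on $\Lambda$ the quadratic form and the linear form
\[ \Psi_2=\sum_x\Psi_x,\qquad \Psi_1=\sum_{\text{bottom}}h-\frac12\sum_x\epsilon k_x, \]
where the first sum in $\Psi_1$ is over the $\nu$ bottom ends of the braid. For a state $k$ let
\[ \Theta(k)=\prod_x\epsilon^{k_x}(-1)^{k_\ql+k_\qr}\cdot v^{\Psi_2(k)+\Psi_1(k)}\,W(k). \]

\begin{proposition}\label{propState}
Fix $\bn\in\ZZ^{d+1}$. For every large $t$, the sum of $\Theta(k)$ over the states with colors $\bn$ and $\sum_xk_x\le t$ is equal to $J_L(\bn)$.
\end{proposition}
\begin{proof}
The cutoff factors say that each $n_j$ is positive and that $h_j$ is a weight of the $n_j$-dimensional module. The sum is therefore finite. Fix the $h_j$ and the $k_x$, and sum over the decompositions of each $k_x$. We apply Lemma \ref{lemFour} with $\eta=\epsilon$ and $(k_{+-},k_{-+})=(k_\qr,k_\ql)$. We take $(k_{++},k_{--})=(k_\qb,k_\qt)$ if $\epsilon=1$, and $(k_{++},k_{--})=(k_\qt,k_\qb)$ if $\epsilon=-1$. The result is the product of the entries \eqref{eqEntry} and of the factor $v^{\sum_{\text{bottom}}h}$.

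Suppose that some $h$ is not a weight of the module on its component. Follow that component from its marked segment up to the first pass at which $h$ leaves the set of weights. One of the two factors $\langle\cdot\rangle_{k_x}$ vanishes at this crossing. The terms which survive are thus exactly those of the trace defining $J_L(\bn)$, and their number is finite.
\end{proof}

Let $Q$ be the symmetric bilinear form on $\Lambda$ with $Q(k,k)=2\Psi_2(k)$, and define
\begin{equation}\label{eqLag}
\LL=\bigl\{(\kappa,y)\in\Lambda\times\RR^N\ \big|\ y\cdot k=Q(\kappa,k)\text{ for all }k\in\Lambda\bigr\}.
\end{equation}
This is a rational subspace, it is isotropic because $Q$ is symmetric, and it has dimension $N$. So it is Lagrangian. For $w=(\kappa,y)\in\LL$ we write $n_j(w)$ for the colors of $\kappa$. If $w$ is tropical we put
\[ \chi^*(w)=\Psi_1(\kappa)-\|w\|. \]

\subsection{Weight systems}
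We now give coordinates on $\LL$ which will be the edge weights of a surface. Cut the diagram into {\em arcs} at all passes and marks. The over-passes and over-marks are called {\em over-events}, and the others {\em under-events}.

\begin{definition}
A weight system consists of real numbers $n_j$ for the components, $\rho$ for the regions, $\eta_x$ for the crossings, and $\alpha,\beta$ for the arcs. We require that $\alpha$ does not change at over-events and that $\beta$ does not change at under-events.
\end{definition}

Let $a$ be a quadrant of a crossing $x$. Denote by $\rho_a$ the number of its region, by $\alpha_a$ the value of $\alpha$ on the arc of the under strand which bounds $a$, and by $\beta_a$ the value of $\beta$ on the arc of the over strand which bounds $a$. Let $\alpha_o$ and $\beta_u$ be the values at the two passes. Let $l^o_a$ be $1$ if $a$ is to the left of the over strand and $0$ otherwise, and define $l^u_a$ in the same way for the under strand. Put
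\begin{equation}\label{eqG}
G_a=\eta_x+\rho_a,\qquad G'_a=\alpha_a+\beta_a,\qquad G''_a=(\alpha_o-l^o_an_o)+(\beta_u+l^u_an_u).
\end{equation}
On each segment let $h=\rho_{\mathrm{right}}-\rho_{\mathrm{left}}$. With $s_\qb=s_\qt=-\epsilon$ and $s_\ql=s_\qr=\epsilon$, we associate to the weight system the vector $w=(\kappa,y)$ with coordinates
\begin{equation}\label{eqW}
\begin{aligned}
k_a&=\tfrac{s_a}2(G_a-G'_a),&\qquad y_a&=G''_a-\tfrac12(G_a+G'_a),\\
k_j^-&=\tfrac12(n_j-h_j),& y_j^-&=\text{jump of $\beta$ at the over-mark of }L_j,\\
k_j^+&=\tfrac12(n_j+h_j),& y_j^+&=\text{jump of $\alpha$ at the under-mark of }L_j.
\end{aligned}
\end{equation}
Jumps are taken along the orientation of the braid.

\begin{proposition}\label{propWeights}
The formulas \eqref{eqW} define a linear map from the space of weight systems onto $\LL$.
\end{proposition}
\begin{proof}
There are four steps.

\smallskip

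\textbullet~{\em The point $\kappa$ lies in $\Lambda$.} Since $G'_\qb+G'_\qt=G'_\ql+G'_\qr$, we have $2k_x=\epsilon(\rho_\ql+\rho_\qr-\rho_\qb-\rho_\qt)$. This is the jump of $h$ at $o$, and the opposite of its jump at $u$. We also note that
\begin{equation}\label{eqRho}
\rho_\qr-\rho_\ql=\bar h_o+\bar h_u,\qquad\rho_\qt-\rho_\qb=\epsilon(\bar h_u-\bar h_o).
\end{equation}

\smallskip

\textbullet~{\em Identities at a crossing.} On each arc put $\pi=\alpha-\beta-n/2$, where $n$ is the color of the arc. At each event let $\delta$ be the jump of $\pi$ and $\bar\pi$ the mean of its two values. Then $G'_\qb-G'_\qt=\delta_o-\delta_u$ and $G'_\ql-G'_\qr=\epsilon(\delta_o+\delta_u)$. Together with \eqref{eqRho} this gives
\begin{equation}\label{eqAB}
A_x=\delta_o+\epsilon\bar h_u,\qquad B_x=-\delta_u-\epsilon\bar h_o.
\end{equation}
Regard $\Psi_x$ as a function of the independent variables $k_a,\bar h_o,\bar h_u,n_o,n_u$. By \eqref{eqAB},
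\begin{equation}\label{eqDh}
\partial\Psi_x/\partial\bar h_o=-\delta_o/2,\qquad\partial\Psi_x/\partial\bar h_u=-\delta_u/2.
\end{equation}
Let $\bar G'$ and $\bar G''$ be the means over the four quadrants. We have $\bar G''-\bar G'=\bar\pi_o-\bar\pi_u$. If $a'$ is the quadrant opposite to $a$, then $G'_a+G'_{a'}=2\bar G'$, so that
\[ y_a=(\bar\pi_o-\bar\pi_u)+(G''_a-\bar G'')+\tfrac12(\rho_{a'}-\rho_a)-s_ak_{a'}. \]
The difference $G''_a-\bar G''$ is $\pm\frac\epsilon2(n_o+n_u)$ for $a=\qb,\qt$ respectively, and $\pm\frac12(n_o-n_u)$ for $a=\qr,\ql$ respectively. Using \eqref{eqRho} we conclude that
\begin{equation}\label{eqY}
y_a=\partial\Psi_x/\partial k_a+\bar\pi_o-\bar\pi_u.
\end{equation}

\smallskip

\textbullet~{\em The vector $w$ lies in $\LL$.} Let $\dot k$ be any element of $\Lambda$, with associated numbers $\dot h$ and $\dot n_j$. By \eqref{eqDh},
\[ Q(\kappa,\dot k)=\sum_x\Bigl(\sum_a\frac{\partial\Psi_x}{\partial k_a}\dot k_a-\frac{\delta_o\dot{\bar h}_o+\delta_u\dot{\bar h}_u}2+\frac{A_x\dot n_o+B_x\dot n_u}2\Bigr). \]
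The jumps of $\pi\dot h$ along $L$ add up to $0$. The jumps of $\pi$ at the two marks of $L_j$ are $-y_j^-$ and $y_j^+$. Hence
\[ -\frac12\sum_x\bigl(\delta_o\dot{\bar h}_o+\delta_u\dot{\bar h}_u\bigr)=\sum_x(\bar\pi_o-\bar\pi_u)\dot k_x+\frac12\sum_j(y_j^+-y_j^-)\dot h_j. \]
By \eqref{eqAB}, twice the coefficient of $\dot n_j$ is
\[ \Bigl(\sum_o\delta_o-\sum_u\delta_u\Bigr)+\Bigl(\sum_o\epsilon\bar h_u-\sum_u\epsilon\bar h_o\Bigr), \]
where the sums run over the over-passes and the under-passes of $L_j$. By \eqref{eqRho}, the second bracket is the total jump of $\frac12(\rho_{\mathrm{left}}+\rho_{\mathrm{right}})$ along $L_j$, which is $0$. The total jumps of $\beta$ and $\alpha$ along $L_j$ also vanish, so $\sum_o\delta_o=y_j^-$ and $\sum_u\delta_u=-y_j^+$. With \eqref{eqY} we obtain
\[ Q(\kappa,\dot k)=\sum_ay_a\dot k_a+\sum_j\Bigl(y_j^-\frac{\dot n_j-\dot h_j}2+y_j^+\frac{\dot n_j+\dot h_j}2\Bigr)=y\cdot\dot k. \]

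\smallskip

\textbullet~{\em Surjectivity.} The space of weight systems has dimension
\[ (d+1)+(c+2)+c+2(c+d+1)=N+d+3. \]
Suppose $w=0$. Then all $n_j$ and $h$ vanish, so $\rho$ is constant. By \eqref{eqAB} and \eqref{eqW}, the numbers $\alpha$ and $\beta$ are constant along each component. By \eqref{eqY} and the connectedness of the diagram, $\pi$ is constant. Finally $k_a=0$ determines $\eta_x$. So the kernel has dimension at most $d+3$, and the image has dimension at least $N=\dim\LL$.
\end{proof}

By \eqref{eqW}, the triples $(G_a,G'_a,G''_a)$ and $(s_ak_a,-s_ak_a,y_a)$ differ by a constant. Thus $w$ is tropical if and only if
\begin{equation}\label{eqTropW}
\begin{gathered}
\max(G_a,G'_a,G''_a)\text{ is attained at least twice, for each quadrant }a,\\
y_j^-(n_j-h_j)=y_j^+(n_j+h_j)=0\text{ for each }j.
\end{gathered}
\end{equation}

\subsection{Surfaces}
\begin{proposition}\label{propSurface}
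Let $w\in\LL$ be rational, tropical and extremal, with $n_0(w)>0$. There are $\lambda>0$ and a connected surface $F$, properly embedded in the exterior of $L$, such that $\partial F$ consists of $|n_j(w)|/\lambda$ longitudes of each $L_j$ and $\chi^*(w)\le\lambda\chi(F)$.
\end{proposition}
\begin{proof}
Choose a rational weight system mapping to $w$. Adding the same constant to all $\rho,\eta,\alpha,\beta$ does not change $w$, and it increases the number of normal arcs or triangles at every corner in the construction below. After adding a large constant and multiplying $w$ by a positive integer, we can assume that all the numbers of arcs and discs are non-negative integers. We describe a surface by a movie.

\smallskip

\textbullet~{\em The pages.} View $S^3$ as an open book whose binding is the braid axis. Each page is a disc with $\nu$ punctures, which we draw on a line from left to right. Fix two {\em poles} on the binding, $\sN$ in front and $\sS$ behind. We arrange that the crossings and the marks occur on different pages.

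Away from the crossings we triangulate a page as follows. First, $\nu+1$ edges from $\sN$ to $\sS$ cut it into bigons with one puncture each; the first and the last of these edges are the two halves of the binding. Then each puncture is joined to $\sN$ and to $\sS$, which cuts its bigon into a left and a right triangle. The $\sN\sS$ edges correspond to the regions of the diagram and receive the weights $\rho$. The bigons correspond to the arcs.

In the bigon of an arc with numbers $n,\alpha,\beta$, select one of the two inner edges as the {\em cut edge}. The weights of the $\sN$-edge and of the $\sS$-edge, as seen from the two triangles, are:
\[ \begin{array}{c|cc}
\text{cut edge}&\text{left triangle}&\text{right triangle}\\ \hline
\text{the $\sN$-edge}&(\alpha-n,\ \beta)&(\alpha,\beta)\\
\text{the $\sS$-edge}&(\alpha,\ \beta+n)&(\alpha,\beta)
\end{array} \]
Draw in each triangle the normal arcs with these weights, and join them across the edges. On a cut edge we join them starting from the pole. The $|n|$ innermost endpoints on one side are left over. We extend these across the cut edge and then alongside it, to the boundary of a small disc around the puncture. This gives a system of disjoint curves on the page.

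The two rows of the table differ only by $|n|$ arcs around the puncture in the left triangle. So a change of cut edge is realized by an isotopy which slides the $|n|$ ends along the left half of the small circle.

\smallskip

\textbullet~{\em The crossings.} Let $O$ and $U$ be the punctures of the over and under strands, and take $\sN O$ and $\sS U$ as cut edges. Cut along them, the union of the two bigons is a hexagon, with diagonals $\sS O$, $\sN\sS$ and $\sN U$. We perform four flips: first $\sN\sS\to OU$, then $\sS O\to\sN U$ and $\sN U\to\sS O$, and last $OU\to\sN\sS$. The half twist in which $O$ passes in front of $U$ carries the resulting triangulation to the standard one.

Each flip is a tetrahedron with vertices $\sN,\sS,O,U$. The first corresponds to the quadrant $\qb$, the next two to $\ql$ and $\qr$, and the last to $\qt$. In the tetrahedron of the quadrant $a$ the weights are
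\[ \begin{array}{cc|cc|cc}
OU&\sN\sS&\sN U&\sS O&\sN O&\sS U\\ \hline
\eta_x&\rho_a&\alpha_a&\beta_a&\alpha_o-l^o_an_o&\beta_u+l^u_an_u
\end{array} \]
They agree on the faces shared by two tetrahedra, and they agree with the weights of the pages before and after the crossing. The sums over opposite edges are $G_a,G'_a,G''_a$. By \eqref{eqTropW} and \S\ref{subNormal}, each flip is filled by a family of discs, and we extend the movie by a product elsewhere.

The two diagonals of the flip form the pair with sum $G_a$ if $a=\qb,\qt$, and the pair with sum $G'_a$ if $a=\ql,\qr$. In both cases the number of saddles is
\begin{equation}\label{eqSaddles}
\max(0,\epsilon k_a)=\tfrac12\bigl(|k_a|+\epsilon k_a\bigr).
\end{equation}

\smallskip

\textbullet~{\em The marks.} At the over-mark of $L_j$, take the $\sN$-edge as cut edge. The bigon becomes a square, whose diagonal is the $\sS$-edge. The two sums of opposite sides are $\rho_{\mathrm{left}}+\alpha$ and $\rho_{\mathrm{right}}+\alpha-n_j$. So $|k_j^-|$ arcs of the curve system join opposite sides of the square.

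If $y_j^-=0$, the movie is a product. Otherwise $k_j^-=0$ by \eqref{eqTropW}, and all the arcs in the square cut off corners. The jump of $\beta$ adds $y_j^-/2$ arcs at each end of the diagonal and removes as many at each of the two other corners. We realize this by $|y_j^-|/2$ saddles. At the under-mark we exchange the roles of the two poles and use $|y_j^+|/2$ saddles.

\smallskip

\textbullet~{\em Boundary and Euler characteristic.} After a full turn we are back at the initial curve system. The endpoints on the binding have not moved. We obtain a compact surface $\tilde F$, properly embedded in the exterior of $L$. Its boundary on $L_j$ is transverse to the pages and meets each meridian $|n_j|$ times. It never meets the point of the small circle which faces right, and that point describes the blackboard longitude. So this boundary consists of $|n_j|$ longitudes.

Let $\rho_{\mathrm{out}}$ and $\rho_{\mathrm{in}}$ be the weights of the left and right halves of the binding. The pages foliate $\tilde F$ transversally to its boundary. The singular points are the $\rho_{\mathrm{out}}+\rho_{\mathrm{in}}$ points on the binding, of index $1$, and the saddles. Let $\sigma$ be the number of saddles. Then $\chi(\tilde F)=\rho_{\mathrm{out}}+\rho_{\mathrm{in}}-\sigma$. On the other hand $\sum_{\text{bottom}}h=\rho_{\mathrm{in}}-\rho_{\mathrm{out}}$. By \eqref{eqSaddles} and the count at the marks,
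\begin{equation}\label{eqChi}
\chi^*(w)=\rho_{\mathrm{in}}-\rho_{\mathrm{out}}-\sigma=\chi(\tilde F)-2\rho_{\mathrm{out}}\le\chi(\tilde F).
\end{equation}

\smallskip

\textbullet~{\em Passing to a component.} Let $F$ be a component of $\tilde F$ with boundary on $L_0$. It is made of some of the arcs and discs above. Counting its points on the edges gives another weight system. In this system the color of $L_j$ is the number of boundary components of $F$ on $L_j$, taken with the sign of $n_j$. Let $w'\in\LL$ be the corresponding vector.

In a tetrahedron, $w_a$ is the number of quadrilaterals times a vector which depends only on their type. At a mark, the two coordinates count the arcs joining opposite sides and the saddles, and at most one of these two kinds occurs in $\tilde F$. So $w'_a\in\RR w_a$ for every index $a$. Since $w$ is extremal and $n_0(w')>0$, we have $w=\lambda w'$ with $\lambda>0$. The computation \eqref{eqChi} applies to $F$ and gives $\chi^*(w)=\lambda\chi^*(w')\le\lambda\chi(F)$.
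\end{proof}

\subsection{Proof of Theorem \ref{thmRecIntro}}\label{subRec}
Apply Theorem \ref{thmAlg} to the subspace \eqref{eqLag}, and to the vector $\xi$ such that $X^\xi$ is the multiplication by $v^{k_0^-+k_0^+}=v^{n_0}$. Then $\omega(w,\xi)=n_0(w)$, so $\xi\notin\LL$. We get an element of $\TT$ which annihilates $W$.

Let $w=(\kappa,y)\in\LL_\ZZ$ and let $k$ be a state. Then $k+\kappa$ is a state. Its sign in $\Theta$ is that of $k$, because $\kappa$ is even. Moreover $\Psi_2(k+\kappa)=\Psi_2(k)+y\cdot k+\frac12y\cdot\kappa$. Therefore
\[ \prod_x\epsilon^{k_x}(-1)^{k_\ql+k_\qr}\cdot v^{\Psi_2(k)+\Psi_1(k)}\,(X^wW)(k)=v^{-\Psi_1(\kappa)}\,\Theta(k+\kappa). \]
Our element thus gives a linear relation between finitely many shifts of $\Theta$, whose coefficients depend on the state only through $n_0$. Sum it over the states with colors $\bn$ and $\sum_xk_x\le t$, with $t$ large. By Proposition \ref{propState} we obtain the recurrence for $J_L$ in which $X^w$ is replaced by $v^{-\Psi_1(\kappa)}\tau^{\bn(w)}$ and $X^\xi$ by $v^{n_0}$.

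Up to a unit, the factor $X^{w_i}-v^{e_i}$ becomes $\tau^{\ba_i}-v^{b_i}$, with $\ba_i=\bn(w_i)$ and $b_i=e_i+\Psi_1(\kappa_i)$. This is an integer and it is at most $\chi^*(w_i)$. Proposition \ref{propSurface} provides $F_i$ and $\lambda_i$. \qed

\begin{example}
For the $0$-framed unknot, $J_L(n)=[n]$ is annihilated by $(\tau-v)(\tau-v^{-1})$ for $n\geq0$, and the exponent $1$ is the Euler characteristic of the disc. For two parallel copies of a framed knot, $J_L$ is annihilated by $(\tau_0\tau_1-1)(\tau_0\tau_1^{-1}-1)$ on positive colors, and the surface is the annulus between the two copies.
\end{example}

\section{Main application: discs, annuli and cobordisms}
We now specialize the recurrence at roots of unity. Let $DM=M\cup_{\partial M}(-M)$ be the double of $M$. It has two properties that we need: its invariants are squared norms, and it retracts onto $M$.

\subsection{Gaps in the support}
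Let $\gamma_0,\dots,\gamma_d\subset\partial M$ be disjoint simple closed curves. Decompose $Z_p(M)=\sum Z_\bfm$ as in item 4 of \S\ref{subTQFT}, and put
\[ \Supp_p=\bigl\{\bfm\in(\ZZ/p\setminus0)^{d+1}\ \big|\ Z_\bfm\ne0\bigr\}. \]
This set is invariant under changing the sign of any coordinate. We regard $\Gamma=\gamma_0\cup\dots\cup\gamma_d$ as a link in $DM$, framed by $\partial M$, and we write $\mathbf{e}_0=(1,0,\dots,0)$.

\begin{proposition}\label{propGap}
There are an integer $s\ge1$ and finitely many pairs $(\ba_i,b_i)\in\ZZ^{d+1}\times\ZZ$ with $a_{i0}>0$, all independent of $p$, with the following properties.
\\1. If $\bfm\in\Supp_p$ and $\bfm+j\mathbf{e}_0\notin\Supp_p$ for $1\le j\le s$, then $\ba_i\cdot\bfm\equiv b_i\pmod p$ for some $i$.
\\2. For each $i$ there are $\lambda_i>0$ and a connected surface $\hat F_i$, properly embedded in the exterior of $\Gamma$ in $DM$, such that $\partial\hat F_i$ consists of $|a_{ij}|/\lambda_i$ longitudes of each $\gamma_j$ and $b_i\le\lambda_i\chi(\hat F_i)$.
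\end{proposition}
\begin{proof}
By items 3 and 4 of \S\ref{subTQFT}, the invariant of $(DM,\Gamma)$ with colors $\bn$ is, up to a non-zero constant,
\begin{equation}\label{eqDouble}
\sum_{\bfm\in(\ZZ/p\setminus0)^{d+1}}\frac{\|Z_\bfm\|^2}{\prod_j\{m_j\}}\,v^{\bfm\cdot\bn}.
\end{equation}
Present $DM$ by surgery on a link $L'\subset S^3$, and $\Gamma$ as a framed link in the complement of $L'$. Let $L=\Gamma\cup L'$. Expand the periodic function of item 1 as
\[ J_L(\bn,\bn')=\sum_{\bfm,\bfm'}\hat J(\bfm,\bfm')\,v^{\bfm\cdot\bn+\bfm'\cdot\bn'}. \]
Since it is odd in each variable, item 2 shows that \eqref{eqDouble} is a non-zero multiple of $\sum_\bfm\hat J(\bfm,\mathbf{1})v^{\bfm\cdot\bn}$, where $\mathbf{1}=(1,\dots,1)$. So $\Supp_p$ is the support of $\hat J(\cdot,\mathbf{1})$.

Apply Theorem \ref{thmRecIntro} to $L$, and write its data as $(\ba_i,\ba'_i)$, $b'_i$, $\lambda_i$ and $F_i$. The recurrence has coefficients in $\Bbbk$, so it can be specialized. It holds for all large colors, and hence for the periodic function. Its Fourier coefficient at $(\bfm,\mathbf{1})$ reads
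\[ \prod_i\bigl(v^{\ba_i\cdot\bfm+\ba'_i\cdot\mathbf{1}}-v^{b'_i}\bigr)\,\hat J(\bfm,\mathbf{1})+\sum_{j=1}^sc_j\,\hat J(\bfm+j\mathbf{e}_0,\mathbf{1})=0, \]
for some complex numbers $c_j$. As $v$ has order $p$, item 1 of the proposition follows with $b_i=b'_i-\ba'_i\cdot\mathbf{1}$.

The longitudes of $L'$ bound discs in the surgery solid tori. Capping off $F_i$ with such discs gives $\hat F_i$, and
\[ \lambda_i\chi(\hat F_i)=\lambda_i\chi(F_i)+\sum_j|a'_{ij}|\ge b'_i-\ba'_i\cdot\mathbf{1}=b_i.\qedhere \]
\end{proof}

\subsection{Discs and annuli}\label{subDiscs}
\begin{proof}[Proof of Theorem \ref{thmDiscIntro}]
1. If $\gamma$ bounds a disc, it is a $0$-framed unknot in $M$, and $C_\gamma Z_p(M)=[2]Z_p(M)$.

2. By Dehn's lemma $\gamma$ is not null-homotopic in $M$. Since $DM$ retracts onto $M$, it is not null-homotopic in $DM$ either. Apply Proposition \ref{propGap} with $d=0$. Each $\hat F_i$ is connected, has non-empty boundary, and is not a disc. So $\chi(\hat F_i)\le0$ and $b_i\le0$.

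Say that $m\in\Supp_p$ is {\em terminal} if none of $m+1,\dots,m+s$ is in $\Supp_p$. Let $a$ be the product of the positive integers $a_{i0}$. There is then a constant $b_{\max}$, independent of $p$, such that every terminal $m$ satisfies
\begin{equation}\label{eqTerminal}
am+b\equiv0\pmod p\quad\text{for some integer $b$ with }0\le b\le b_{\max}.
\end{equation}

Assume that $p>a$ and that $\Supp_p$ is non-empty. If no element is terminal, then $\Supp_p$ has at least $p/s$ elements. Otherwise lift $\Supp_p$ to $\ZZ$, and take a maximal sequence $m_1<\dots<m_k$ of its elements whose consecutive differences are at most $s$. We have $m_k-m_1<p$. The element $m_k$ is terminal, and so is $-m_1$ by the symmetry of $\Supp_p$. By \eqref{eqTerminal} there are $b,b'\in[0,b_{\max}]$ with $am_k+b\equiv-am_1+b'\equiv0$. So the non-negative integer
\[ a(m_k-m_1)+b+b' \]
is divisible by $p$. If it were zero, we would have $b=0$ and hence $m_k\equiv0$, whereas $0\notin\Supp_p$. So it is at least $p$, and $k\ge(p-2b_{\max})/(as)$.

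Each eigenspace of $C_\gamma$ corresponds to a pair $\pm m$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmAnnIntro}]
If the curves cobound an annulus, or both bound discs, then they are isotopic as framed knots in $M$. This gives the converse statement.

Assume the equality for an infinite set of primes at which $Z_p(M)\ne0$, and consider only these primes. If $\gamma_0$ bounds a disc, then $Z_p(M)$ is an eigenvector of $C_{\gamma_1}$, so $\gamma_1$ bounds a disc by Theorem \ref{thmDiscIntro}. Suppose that $\gamma_0$ does not bound a disc, and apply Proposition \ref{propGap} with $d=1$.

The hypothesis says that $\Supp_p\subset\{m_0=\pm m_1\}$. By Theorem \ref{thmDiscIntro}, the number of $m$ with $(m,m)\in\Supp_p$ tends to infinity with $p$. For $1\le j\le s<p$, the point $(m+j,m)$ can lie in $\Supp_p$ only if $2m+j\equiv0$. So all but at most $s$ of these $m$ satisfy
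\[ (a_{i0}+a_{i1})\,m\equiv b_i\pmod p \]
for some $i$. For $p$ large, one of these finitely many congruences has two solutions, so $p$ divides both $a_{i0}+a_{i1}$ and $b_i$. These integers do not depend on $p$, so for $p$ large they are both zero.

For this $i$, the connected surface $\hat F_i$ has boundary on both curves, and $\chi(\hat F_i)\geq0$. It is therefore an annulus joining a longitude of $\gamma_0$ to a longitude of $\gamma_1$. Retracting onto $M$, we see that the two curves cobound a singular annulus in $M$. By the theorem of Shapiro and Whitehead \cite{SW}, a non-empty subset of $\{\gamma_0,\gamma_1\}$ is the boundary of an embedded planar surface. Neither curve is null-homotopic, so this surface is an annulus.
\end{proof}

\subsection{Handlebodies and cylinders}\label{subCob}
\begin{proof}[Proof of Theorem \ref{thmCobIntro}]
1. The vector $Z_p(H)$ is non-zero. Choose a complete system of disjoint meridians of $H$. For each of them $Z_p(H)$ is an eigenvector of the curve operator, and hence so is $Z_p(M)$ for infinitely many $p$. By Theorem \ref{thmDiscIntro} these curves bound discs in $M$, which can be made disjoint by the usual innermost circle argument. A regular neighborhood of the union of $\partial M$ and of these discs is a copy of $H$ with an open ball removed. So $M\cong H\#M_0$.

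\smallskip

2. Composing with the mapping cylinder of $f^{-1}$, we can assume that $Z_p(M)$ is a non-zero multiple of the identity. Let $\gamma\subset\Sigma$ be an essential simple closed curve, with copies $\gamma_-\subset\partial_-M$ and $\gamma_+\subset\partial_+M$. The identity commutes with $C_\gamma$. Seen as a vector of $V_p(\partial M)$, it therefore satisfies $C_{\gamma_-}Z_p(M)=C_{\gamma_+}Z_p(M)$. The operator $C_\gamma$ is not a scalar for $p$ large, so neither $\gamma_-$ nor $\gamma_+$ bounds a disc. Thus $\partial M$ is incompressible, and by Theorem \ref{thmAnnIntro} the curves $\gamma_-$ and $\gamma_+$ cobound an annulus for every $\gamma$.

Write $M=M'\#M_0$, where $M'$ is the prime summand which contains $\partial_-M$. A non-trivial element of a factor of a free product is not conjugate into another factor. So $M'$ also contains $\partial_+M$, and $M_0$ is closed. The manifold $M'$ is irreducible with incompressible boundary, and $\gamma_-$ is homotopic to $\gamma_+$ in $M'$.

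By the theory of Jaco--Shalen and Johannson \cite{JS,Jo}, every essential singular annulus of $M'$ can be homotoped into the characteristic submanifold. Hence every essential simple closed curve of $\partial_-M$ can be homotoped into the intersection of this submanifold with $\partial_-M$. This intersection is an incompressible subsurface, and so it is all of $\partial_-M$. The component of the characteristic submanifold containing it is either an $I$-bundle over a closed surface or, if $g=1$, a Seifert manifold.

In the first case that component is $M'$, and it is a product because it has two boundary components. In the second case it contains essential annuli joining its boundary tori with infinitely many slopes. Only one slope can be vertical, so there is a horizontal one, and the component is $T^2\times I=M'$.

Thus $M'$ is the mapping cylinder of a mapping class $z$ which fixes every unoriented simple closed curve. Such a class commutes with all Dehn twists, and so it is central.
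\end{proof}

\begin{remark}
The marking and the parametrizations of a morphism $M:S\to S'$ of $\mathrm{Cob}$ identify $\partial M$ with a closed connected surface which depends only on $S$ and $S'$. Item 1 then says that a morphism whose underlying manifold is a handlebody, for instance a mapping cylinder, is determined among {\em all} morphisms from $S$ to $S'$ by the lines spanned by its vectors, up to a closed summand. For manifolds which embed in $S^3$, such as exteriors of tangles, that summand is trivial.
\end{remark}

\subsection{Skein modules at generic \texorpdfstring{$q$}{q}}
Let $\mathcal{S}(M)$ be the Kauffman bracket skein module of $M$ over $\QQ(A)$. For a simple closed curve $\gamma\subset\partial M$, let $\gamma^j\in\mathcal{S}(M)$ be the class of $j$ parallel copies of $\gamma$.

\begin{corollary}\label{corSkein}
Assume that $M$ is visible.
\\1. The skeins $\gamma^0,\gamma^1,\gamma^2,\dots$ are linearly independent unless $\gamma$ bounds a disc.
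\\2. Two disjoint simple closed curves of $\partial M$ are equal in $\mathcal{S}(M)$ if and only if they cobound an annulus or both bound discs.
\end{corollary}
\begin{proof}
After clearing denominators, a non-trivial linear relation in $\mathcal{S}(M)$ holds in the skein module over $\ZZ[A^{\pm1}]$. Its non-zero coefficients remain non-zero at $A=-v^{1/2}$ for all large $p$. At this value the skein module maps to $V_p(\partial M)$, and $\gamma^j$ is sent to $(-C_\gamma)^jZ_p(M)$. So a relation between the $\gamma^j$ bounds the number of eigenspaces in Theorem \ref{thmDiscIntro}, and an equality between two curves gives the hypothesis of Theorem \ref{thmAnnIntro}. The converse in item 2 holds because the curves are then isotopic as framed knots.
\end{proof}

\appendix

\section{The four-term expansion}
Here we prove the identity used in Proposition \ref{propState}. The notation $\langle z\rangle_k$ is that of \S\ref{subJones}.

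\begin{lemma}\label{lemFour}
For $k\ge0$ and either sign $\eta=\pm1$,
\[ \frac{\langle z\rangle_k\langle z'\rangle_k}{\{k\}!}=\sum\frac{(-1)^{k_{+-}+k_{-+}}\;v^{zA+z'B+\eta(k_{++}k_{--}-k_{+-}k_{-+})}}{\{k_{++}\}!\,\{k_{+-}\}!\,\{k_{-+}\}!\,\{k_{--}\}!}. \]
The sum is over the decompositions $k=k_{++}+k_{+-}+k_{-+}+k_{--}$ into non-negative integers, and
\[ A=k_{++}+k_{+-}-k_{-+}-k_{--},\qquad B=k_{++}-k_{+-}+k_{-+}-k_{--}. \]
\end{lemma}
\begin{proof}
Write $\qbin{k}{i}=\{k\}!/(\{i\}!\{k-i\}!)$. The quantum binomial theorem gives
\[ \langle z\rangle_k=\sum_{i=0}^k(-1)^{k-i}\qbin{k}{i}v^{z(2i-k)}. \]
Expand $\langle z'\rangle_k$ in the same way, with index $j$. The quantum Vandermonde identity, which holds with either sign $\eta$, reads
\[ \qbin{k}{j}=\sum\qbin{i}{k_{++}}\qbin{k-i}{k_{-+}}v^{\eta(k_{++}k_{--}-k_{+-}k_{-+})}, \]
where the sum is over the decompositions with $k_{++}+k_{+-}=i$ and $k_{++}+k_{-+}=j$. It remains to substitute, and to note that $2i-k=A$, $2j-k=B$ and $i+j\equiv k_{+-}+k_{-+}\pmod 2$.
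\end{proof}

\end{document}
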